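# Scaling limit and disorder relevance for the random-phase Sine-Gordon model below the Cardy–Ostlund temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** The random-phase Sine-Gordon model is the planar lattice free field $\varphi$ tilted by $\exp(g\sum_x \operatorname{Re}(\omega_x e^{i\beta\varphi_x}))$, where the $\omega_x$ are independent, rotation invariant and quenched. Cardy and Ostlund predicted in 1982 that arbitrarily weak disorder is relevant for $\beta^2<4\pi$. We prove two forms of this prediction in the whole of that range. First, on a torus of side $N$ with $g\asymp N^{\beta^2/4\pi-1}$, the quenched Gibbs measure converges to a universal non-Gaussian measure, which is a function of a complex white noise. This constructs the continuum model at every coupling, including the regime $2\pi\le\beta^2<4\pi$ where Wiener chaos expansions fail. Second, for Gaussian disorder of fixed small strength $g$ and in arbitrarily large volume, the logarithmic growth rate of the height variance exceeds that of the free field by an amount which does not vanish with $g$. The proofs rest on a recursion for conditional cumulants, in which distinct charge configurations are orthogonal with respect to the disorder.

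## 1. Introduction

### 1.1. Surfaces on a disordered substrate

The random-phase Sine-Gordon model is the random surface with Hamiltonian
$$
\frac12\sum_{x\sim y}(\varphi_x-\varphi_y)^2-g\sum_x\operatorname{Re}\big(\omega_xe^{i\beta\varphi_x}\big)
$$
on a two-dimensional lattice. The $\omega_x$ are usually independent uniform phases or complex Gaussian variables, and $\beta^2$ plays the role of the temperature. The model describes a crystal surface on a disordered substrate, as well as the XY model in a random field without vortices.

Cardy and Ostlund [CO] predicted a phase transition at $\beta^2=4\pi$. Above this value, weak disorder should change the large scale behaviour only by a correction that vanishes with $g$. Below it, the effective disorder should grow under renormalization and become of order one at the *Larkin length* $g^{-1/(1-\beta^2/4\pi)}$. Beyond that length the surface should be glassy, with a height variance growing like the square of the logarithm of the distance [TD, RLW].

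### 1.2. Disorder relevance

There are two standard ways to express that disorder is relevant. The classical one asks that an exponent be shifted by an amount which stays bounded away from zero as $g\to0$. The other, developed in [AKQ, CSZ], asks for a random continuum limit when $g$ and the mesh vanish together.

Such limits are usually obtained by expanding the partition function in Wiener chaos [CSZ, LMS, BS]. This requires the correlation functions of the pure model to be square integrable. Here the two-point function of $e^{i\beta\varphi}$ behaves like $|x-y|^{-\beta^2/2\pi}$, and power counting suggests the following picture.

- For $\beta^2<2\pi$, the two-point function is square integrable.
- For $2\pi\le\beta^2<4\pi$, disorder is still relevant, but the second chaos diverges. The term of order $n$ in the free energy is superficially divergent once $\beta^2\ge4\pi(1-1/n)$. The counterterms are random, and their number is unbounded as $\beta^2\uparrow4\pi$.
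- For $\beta^2\ge4\pi$, polynomially weak disorder disappears in the limit.

### 1.3. Earlier work

Few rigorous results concern this model. Garban and Sepúlveda [GS] proved logarithmic delocalization at high temperature. The low temperature predictions are discussed in [DHP, DEHP]. We know of no earlier construction of the continuum model, even for $\beta^2<2\pi$, and of no proof of relevance. A scaling limit beyond the $L^2$ regime was recently obtained for a pinning model with correlated disorder [SWW].

Without disorder, ultraviolet renormalization is well understood. It has been treated by renormalization group methods [BGN, NRS, DH], and by a martingale method which Lacoin, Rhodes and Vargas [LRV] introduced in dimension one and Bonnefont, Rajamäki and Vargas [BRV] extended to dimension two. These constructions assume that the coefficient of the cosine is bounded, whereas here it converges to a white noise.

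In this paper we prove relevance in both senses for all $\beta^2<4\pi$ (Theorems 2.2–2.4). The conjectured $\log^2$ growth of the variance is not proved here.

## 2. Setup and results

### 2.1. Definitions and assumptions

Let $\mathbb T=\mathbb R^2/\mathbb Z^2$ and $\Lambda=(N^{-1}\mathbb Z/\mathbb Z)^2\subset\mathbb T$, with $N\ge3$. We write $|\cdot|$ for the maximum norm and for the distance it induces on $\mathbb T$. For $p\in\Lambda^*=2\pi\mathbb Z^2\cap(-\pi N,\pi N]^2$, set $\hat f(p)=N^{-2}\sum_xf_xe^{-ip\cdot x}$. The Dirichlet form and its symbol are
$$
\mathcal E(f,h)=\sum_{x\sim y}(f_x-f_y)(h_x-h_y),\qquad D(p)=4\sum_{i=1,2}\sin^2\frac{p_i}{2N}.
$$

Fix $\beta>0$ and put $\eta=\beta^2/4\pi$. Under $P$ (expectation $E$), the field $\varphi$ is the sum of the zero-average Gaussian field with density proportional to $e^{-\mathcal E(\varphi,\varphi)/2}$ and an independent constant $U$, uniform in $[0,2\pi/\beta)$. The Gaussian part has variance $v_N=\frac1{2\pi}\log N+O(1)$ at each site.

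**Assumption 2.1.** Under $\mathbb P$ (expectation $\mathbb E$), the complex variables $(\omega_x)_{x\in\Lambda}$ are i.i.d. Their law does not depend on $N$, is rotation invariant, has moments of all orders, and satisfies $\mathbb E|\omega_x|^2=1$.

We write $\|\cdot\|_r$ for the norm of $L^r(\mathbb P)$. For $g>0$, the partition function and the Gibbs expectation are given by
$$
V(\varphi)=g\sum_x\operatorname{Re}(\omega_xe^{i\beta\varphi_x}),\qquad Z(\omega)=E[e^{V}],\qquad \langle F\rangle=E[Fe^V]/Z(\omega).
$$
For real $h$, the Cameron–Martin formula gives
$$
\log\langle e^{\mathcal E(\varphi,h)}\rangle-\tfrac12\mathcal E(h,h)=\log Z(\omega e^{i\beta h})-\log Z(\omega).\tag{2.1}
$$
The right side has mean zero. Replacing $h$ by $uh$ and differentiating twice in $u$ gives the classical statistical tilt identity [SVBO]:
$$
\mathbb E\langle\mathcal E(\varphi,h)^2\rangle=\mathcal E(h,h)+\mathbb E\big[\langle\mathcal E(\varphi,h)\rangle^2\big].\tag{2.2}
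$$

### 2.2. The scaling limit

Fix $\nu>0$, and let $\mathcal P$ be the space of probability measures on $H^{-\nu}(\mathbb T)$ with the weak topology. Let $\mu_N\in\mathcal P$ be the law under $\langle\cdot\rangle$ of
$$
\Phi=\Pi_N\varphi:=\sum_{0<|p|<\pi N}\hat\varphi(p)e^{ip\cdot x}.
$$
The rescaled disorder and coupling are
$$
\xi_N=N^{-1}\sum_x\omega_x\delta_x,\qquad \lambda_N=gNe^{-\beta^2v_N/2}\asymp gN^{1-\eta}.
$$
By the central limit theorem, $\xi_N$ converges in law in $H^{-3/2}(\mathbb T)$ to a complex white noise $\xi$.

**Theorem 2.2.** *Let $\beta^2<4\pi$ and $\lambda\ge0$. There is a measurable map $\xi\mapsto\mu^\xi_\lambda\in\mathcal P$, depending only on $\beta$ and $\lambda$, with the following property. Under Assumption 2.1, if $g=g_N$ is such that $\lambda_N\to\lambda$, then*
$$
(\xi_N,\mu_N)\longrightarrow(\xi,\mu^\xi_\lambda)\quad\text{in law}.
$$
*The measure $\mu_0^\xi$ is the law $\mu_0$ of the zero-average Gaussian free field.*

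*If instead $\beta^2\ge4\pi$ and $g_N\le N^{-\tau}$ for some $\tau>0$, then $\mu_N\to\mu_0$ in probability.*

The proof identifies $\mu^\xi_\lambda$ as a limit of Wick ordered continuum approximations. The next result shows that disorder survives in this limit.

**Theorem 2.3.** *Let $\beta^2<4\pi$, $\lambda>0$ and $h(x)=\cos(2\pi x_1)$. The mean of $\Phi(h)$ under $\mu^\xi_\lambda$ is a non-constant random variable. Almost surely, $\Phi(h)$ is not Gaussian under $\mu_\lambda^\xi$.*

### 2.3. Roughness at fixed disorder strength

Our last result holds at fixed $g$, uniformly in the volume.

**Theorem 2.4.** *Let $\beta^2<4\pi$ and let the $\omega_x$ be complex Gaussian. There are $g_0,c,C>0$, depending only on $\beta$, such that for all $g\in(0,g_0]$, all $N$, and all $x\in\Lambda$ at lattice distance $n=N|x|\ge1$ from the origin,*
$$
\mathbb E\big\langle(\varphi_x-\varphi_0)^2\big\rangle\ \ge\ \frac1\pi\log n+c\log\big(g^{1/(1-\eta)}n\big)-C .
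$$

At $g=0$ the left side is $\frac1\pi\log n+O(1)$. Since $c$ does not depend on $g$, the coefficient of the logarithm is discontinuous at $g=0$.

### 2.4. Plan of the proofs

Section 3 sets up a recursion for the cumulants of $V$ conditionally on the large scales of the field. Section 4 estimates them. The key point is that distinct charge configurations are orthogonal in $L^2(\mathbb P)$. An electrostatic bound can therefore be applied to each of them without losing the cancellations due to the randomness of $\omega$. Section 5 controls the remainder of the expansion, uniformly in the volume. Section 6 proves Theorem 2.2. Section 7 uses convexity to bound the second Wiener chaos of $\log Z$ from below, and deduces Theorems 2.3 and 2.4.

From [LRV] we take the recursive computation of cumulants along the filtration of scales, the change of measure that absorbs the low orders, and the separate treatment of charged and neutral clusters. Cumulant expansions with local small-field cutoffs are used in [BGN, NRS].

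**Conventions.** We fix $\tau\in(0,1)$ with $\tau\ge1-\eta$, and a number $\bar\lambda\ge gN^\tau$. We set
$$
\ell_k=2^{-k},\qquad a_k=\bar\lambda\,\ell_k^\tau,\qquad K=\lfloor\log_2N\rfloor,\qquad n_0=\lceil4/\tau\rceil .
$$
The number $a_k$ bounds the effective coupling at scale $\ell_k$. Unless otherwise indicated, constants $c,C>0$ depend only on $\beta$, $\tau$ and the law of $\omega_x$.

## 3. Scales and conditional cumulants

### 3.1. Decomposition of the free field

We use the finite range decomposition of Bauerschmidt [B].

**Lemma 3.1.** *There are functions $\gamma_0,\dots,\gamma_K\ge0$ on $\Lambda^*$, with $\sum_k\gamma_k(p)=1/(N^2D(p))$ for $p\ne0$, such that $\Gamma_k(x)=\sum_p\gamma_k(p)\cos(p\cdot x)$ satisfies*
$$
\gamma_k(p)\le C_r\,\ell_k^2(1+\ell_k|p|)^{-r}\quad\text{for every } r,\tag{3.1}
$$
$$
\Gamma_k(x)=0\quad\text{for }x\in\Lambda,\ |x|>2\ell_k,\tag{3.2}
$$
$$
\sum_{i\le k}\Gamma_i(0)=\frac{k\log2}{2\pi}+O(1).\tag{3.3}
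$$
*As $N\to\infty$, each $\gamma_k(p)$ converges, and so does $\sum_k\gamma_k(0)$.*

*Proof.* Take an even Schwartz function $\mathsf f\ge0$ whose Fourier transform is supported in $[-1,1]$, with $\int_0^\infty t\,\mathsf f(t)dt=1$. Define $\vartheta(p)\in[0,\pi]$ by $8\sin^2(\vartheta/2)=D(p)$, and let $W_t(p)=\sum_{n\in\mathbb Z}\mathsf f(t(\vartheta(p)-2\pi n))$. By Poisson summation, $W_t$ is a polynomial of degree at most $t$ in $\cos\vartheta=1-D/4$. Moreover
$$
\int_0^\infty tW_t\,dt=\sum_n(\vartheta-2\pi n)^{-2}=2/D.
$$
Let $\gamma_k=(2N^2)^{-1}\int tW_t\,dt$, integrated over $[N\ell_k,2N\ell_k]$ if $0<k<K$, over $[0,2N\ell_K]$ if $k=K$, and over $[N,\infty)$ if $k=0$. By convention $\gamma_0(0)=0$.

The degree bound gives (3.2). We have $\vartheta\asymp|p|/N$, $W_t\le C_r(1+t\vartheta)^{-r}$ for $t\ge1$, and $tW_t\le C$ for $t\le4$. This gives (3.1). By (3.1), $\sum_{i\le k}\gamma_i(p)=(p_1^2+p_2^2)^{-1}+O(\ell_k^2)$ for $0<|p|\le2^k$, and the other frequencies contribute $O(1)$ in total. This gives (3.3). The convergence follows from $N\vartheta(p)\to((p_1^2+p_2^2)/2)^{1/2}$. ∎

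With independent standard Gaussian variables $\alpha_{k,p},\alpha'_{k,p}$, the same for all $N$, define on $\mathbb T$
$$
\zeta_k(x)=\sum_{p\in\Lambda^*}\sqrt{\gamma_k(p)}\,\big(\alpha_{k,p}\cos p\cdot x+\alpha'_{k,p}\sin p\cdot x\big),\qquad X_k=U+\zeta_0+\dots+\zeta_k .
$$
Modulo constants in $(2\pi/\beta)\mathbb Z$, the restriction of $X_K$ to $\Lambda$ has the law of $\varphi$. We therefore define $P$ and $\langle\cdot\rangle$ on this larger space. Let $\mathcal F_k=\sigma(U,\zeta_0,\dots,\zeta_k)$.

### 3.2. The recursion

For a cutoff $T\le K$, averaging $V$ over $\zeta_{T+1},\dots,\zeta_K$ gives
$$
V_T(\varphi)=g_T\sum_x\operatorname{Re}(\omega_xe^{i\beta\varphi_x}),\qquad g_T=g\,e^{-\frac{\beta^2}2\sum_{k>T}\Gamma_k(0)}\asymp g(N\ell_T)^{-\eta}.
$$
Let $P^T$ be the probability proportional to $e^{V_T(X_T)}P$, so that $P^K$ is the Gibbs measure. For $k\le T$, define $V_k^{(n)}$ by the expansion at $z=0$
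$$
\log E\,e^{zV_T(\varphi+\zeta_{k+1}+\dots+\zeta_T)}=\sum_{n\ge1}z^nV^{(n)}_k(\varphi),
$$
and put $U_k=\sum_{n\le n_0}V_k^{(n)}$. The dependence on $T$ is left implicit.

Let $\mathcal B_k$ be the partition of $\mathbb T$ into $4^k$ dyadic squares, called blocks. For $B\in\mathcal B_T$, let $V_B^{(1)}$ be the part of $V_T$ coming from the sites of $B$, and let $V_B^{(n)}=0$ for $n\ge2$. Write $\kappa$ for joint cumulants with respect to $\zeta_k$. For a family of functions $W=(W_B^{(n)})_{B\in\mathcal B_k}$ and a block $B'\in\mathcal B_{k-1}$, set
$$
\mathcal T_{B'}^{(n)}[W](\varphi)=\sum_{m=1}^n\frac1{m!}\sum_{n_1+\dots+n_m=n}\ \sum_{\substack{B_1,\dots,B_m\in\mathcal B_k\\ B_1\subset B'}}\kappa\big(W_{B_1}^{(n_1)}(\varphi+\zeta_k),\dots,W_{B_m}^{(n_m)}(\varphi+\zeta_k)\big).\tag{3.4}
$$
Define recursively $V_{B'}^{(n)}=\mathcal T_{B'}^{(n)}[V]$. Integrating one scale at a time and identifying powers of $z$ shows that $V_k^{(n)}=\sum_{B\in\mathcal B_k}V_B^{(n)}$.

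Let $S_B^{(n)}$ be the sum of the terms of (3.4) with $W=V$, $m\ge2$ and $B_1=B$. For $B\in\mathcal B_k$ we have $V^{(1)}_B(\varphi)=g_k\sum_{x\in B}\operatorname{Re}(\omega_xe^{i\beta\varphi_x})$, and for $n\ge2$
$$
V_B^{(n)}(\varphi)=\sum_{j=k+1}^T\ \sum_{B'\in\mathcal B_j,\,B'\subset B}E\,S_{B'}^{(n)}(\varphi+\zeta_{k+1}+\dots+\zeta_{j-1}).\tag{3.5}
$$

These functions are homogeneous polynomials of degree $n$, with deterministic coefficients, in the variables $\omega_xe^{i\beta\varphi_x}$ and their conjugates. A joint cumulant vanishes when its arguments split into two independent groups. By (3.2), (3.5) and induction on $n$, it follows that $S_B^{(n)}$ has a bounded number of nonzero terms, and that $S_B^{(n)}$ and $V_B^{(n)}$ involve only sites within distance $R_n\ell_k$ of $B$. Here $R_1=0$ and $R_n=n(2R_{n-1}+3)$.

Put $R=2R_{n_0}+20$. A polynomial of degree at most $n_0$ in these variables, with deterministic coefficients, is called *local at* $B\in\mathcal B_k$ if it involves only sites within distance $R\ell_k/2$ of $B$.

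### 3.3. Two general inequalities

The first is the standard equivalence of moments for polynomials $F$ of degree at most $n$ in $(\omega,\bar\omega)$:
$$
\|F\|_r\le C_{n,r}\|F\|_2.\tag{3.6}
$$
To see it, order the sites. The martingale increment of $F$ at $x$ is $\sum_iP_i(\omega_x)F_{x,i}$, where $(P_i)$ is a fixed finite orthonormal family of centered polynomials, and $F_{x,i}$ has degree at most $n-1$ in the earlier variables. Burkholder's inequality and induction on $n$ give (3.6).

For the second, let $(Y_i)_{i\in I}$ be real random variables with $|Y_i|\le\delta$. Suppose that they have a dependency graph of maximal degree $d$, meaning that disjoint subfamilies joined by no edge are independent. By [FMN, Section 9], the $m$-th cumulant $\kappa_m$ of $\sum_iY_i$ satisfies
$$
|\kappa_m|\le2^{m-1}m^{m-2}|I|(d+1)^{m-1}\delta^m.
$$
For $\delta$ small in terms of $d$, the cumulant series therefore converges, and
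$$
\Big|\log Ee^{\sum_iY_i}-\sum_{m\le n}\frac{\kappa_m}{m!}\Big|\le C_{n,d}\,|I|\,\delta^{n+1}.\tag{3.7}
$$

## 4. Iterative estimate of the cumulants

### 4.1. Statement of the estimates

Grouping the monomials of a local polynomial by their dependence on $\varphi$ gives
$$
F(\varphi)=\sum_qF_q(\omega)\,e^{i\beta(q,\varphi)},\qquad (q,\varphi)=\sum_xq_x\varphi_x,
$$
where $q\in\mathbb Z^\Lambda$ runs over the charge configurations with $\sum_x|q_x|\le n_0$. We have $F_q(\omega e^{i\beta h})=e^{i\beta(q,h)}F_q(\omega)$. By rotation invariance, the $F_q$ are therefore orthogonal in $L^2(\mathbb P)$, and centered for $q\neq0$. Define
$$
[F]_k^2=\sum_{q\ne0}w_k(q)^2\|F_q\|_2^2,\qquad
w_k(q)=\begin{cases}1&\text{if }\sum_xq_x\ne0,\\ \operatorname{diam}(\operatorname{supp}q)/\ell_k&\text{otherwise.}\end{cases}
$$
For any function $f$,
$$
|(q,f)|\le Cw_k(q)\big(\|f\|_\infty+\ell_k\operatorname{Lip}f\big).\tag{4.1}
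$$

**Proposition 4.1.** *Let $k\le T\le K$, $a_k\le1$, $B\in\mathcal B_k$ and $n\le n_0$.*

1. *We have $[V_B^{(n)}]_k\le Ca_k^n$ and $\|S_B^{(n)}(0)\|_2\le Ca_k^n$.*
2. *If $\tilde V_B^{(n)}$ is built with the cutoff $K$ instead of $T$, then $[V_B^{(n)}-\tilde V_B^{(n)}]_k\le Ca_k^n(\ell_T/\ell_k)^{\tau/2}$.*

The proof uses two lemmas. The first is an elementary version, for localized clusters, of the Onsager-type inequality of [LRV].

**Lemma 4.2.** *Let $k<j\le K$, $q\neq0$, $\sum_x|q_x|\le n_0$ and $\operatorname{diam}(\operatorname{supp}q)\le2R\ell_j$. Then*
$$
w_k(q)\,E\,e^{i\beta(q,\zeta_{k+1}+\dots+\zeta_{j-1})}\le C(\ell_j/\ell_k)^{1-\tau}.
$$

The second turns $[F]_k$ into a bound valid for all fields at once. For $B\in\mathcal B_k$, let $B^*$ be the set of sites within distance $R\ell_k$ of $B$. Let $\nabla_e$ be $N$ times the forward difference in the coordinate direction $e$, and set
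$$
|\varphi|_B=\max\{\ell_k^{\,i}\,|\nabla_e^i\varphi(x)|:\ x\in B^*,\ 1\le i\le3,\ e=e_1,e_2\}.
$$
If $B\subset B'\in\mathcal B_j$ with $j\le k$, then
$$
|\varphi|_B\le2^{j-k}|\varphi|_{B'}.\tag{4.2}
$$
By (3.1), the Sobolev embedding and Gaussian concentration,
$$
P(|\zeta_k|_B>t)\le Ce^{-ct^2}.\tag{4.3}
$$
From now on we write $\bar F=F-F(0)$ for a local polynomial $F$.

**Lemma 4.3.** *Let $F$ be local at $B\in\mathcal B_k$ and of degree $n$. There is $F^*(\omega)\ge0$ such that $\|F^*\|_r\le C_r[F]_k$ for every $r$, and*
$$
|\bar F(\varphi)|\le F^*\,(1+|\varphi|_B)^{3n}\quad\text{for all }\varphi\text{ and }\omega.
$$
*If $n=1$, the exponent can be replaced by $2$. Moreover $(F^*)^2$ is a polynomial of degree at most $2n$ in $(\omega_x,\bar\omega_x)_{x\in B^*}$.*

### 4.2. Proof of the lemmas

*Proof of Lemma 4.2.* If $\sum_xq_x=0$, the left side is at most $2R\ell_j/\ell_k$. Otherwise we use $|\Gamma_i(x)-\Gamma_i(0)|\le C|x|/\ell_i$, which follows from (3.1). Since $(\sum_xq_x)^2\ge1$, it gives $E(q,\zeta_i)^2\ge\Gamma_i(0)-C\ell_j/\ell_i$. Summing over $k<i<j$ and using (3.3) bounds the left side by $C(\ell_j/\ell_k)^\eta$, and $\eta\ge1-\tau$. ∎

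*Proof of Lemma 4.3.* Write $\ell=\ell_k$ and $A=1+|\varphi|_B$. Subtracting a constant in $(2\pi/\beta)\mathbb Z$, we may assume $|\varphi|\le CA$ on $B^*$. Let $\chi$ be a smooth function equal to $1$ within distance $R\ell/2$ of $B$ and to $0$ beyond distance $(R/2+1)\ell$, whose derivatives of order $i$ are $O(\ell^{-i})$. By Parseval's identity and the discrete Leibniz rule, for $|u|\le1$,
$$
\sum_p(1+\ell|p|)^4\big|\widehat{\chi e^{iu\beta\varphi}}(p)\big|^2\le C\ell^2A^4,\qquad
\sum_p(1+\ell|p|)^6|\widehat{\chi\varphi}(p)|^2\le C\ell^2A^2.\tag{4.4}
$$

For each $q\ne0$, fix a representation $q=\sum_{i=1}^m\sigma_i\delta_{x_i}$ with signs $\sigma_i$ and $m=\sum_x|q_x|\le n$. Call $\sigma=(\sigma_1,\dots,\sigma_m)$ its type. Then
$$
\bar F(\varphi)=i\beta\int_0^1\sum_{q\ne0}F_q\,(q,\chi\varphi)\prod_{i=1}^m(\chi e^{iu\sigma_i\beta\varphi})(x_i)\,du.
$$
Expand the $m+1$ functions in Fourier series. For a given type, the coefficient of the frequencies $\mathbf p=(p_0,\dots,p_m)$ is
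$$
F_{\sigma,\mathbf p}=\sum_{q\text{ of type }\sigma}F_q\,(q,e^{ip_0\cdot})\prod_{i=1}^me^{ip_i\cdot x_i}.
$$
By Cauchy–Schwarz and (4.4), $|\bar F(\varphi)|\le F^*A^{2n+1}$, where
$$
(F^*)^2=C\sum_{\sigma,\mathbf p}\frac{|F_{\sigma,\mathbf p}|^2}{(1+\ell|p_0|)^{2}}\prod_{i=0}^m\frac{\ell^2}{(1+\ell|p_i|)^{4}} .
$$
Orthogonality and (4.1) give $\|F_{\sigma,\mathbf p}\|_2\le C(1+\ell|p_0|)[F]_k$. The moment bound follows from (3.6) and Minkowski's inequality.

If $n=1$, then $w_k(q)=1$ for every $q\ne0$. We can then expand $\sum_{q\ne0}F_qe^{i\beta(q,\varphi)}$ directly, and likewise its value at $\varphi=0$. The factor $(q,\chi\varphi)$ is absent, and the exponent is $2$. ∎

### 4.3. Proof of Proposition 4.1

We argue by induction on $n$. For $n=1$, a block contains at most $4(N\ell_k)^2$ sites, so
$$
[V_B^{(1)}]_k\le Cg_kN\ell_k\le Cg(N\ell_k)^{1-\eta}\le Ca_k.
$$
Also $S_B^{(1)}=0$, and $V_B^{(1)}$ does not depend on the cutoff.

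Let $n\ge2$ and $B'\in\mathcal B_j$ with $j\ge k$. Cumulants of order at least two ignore constants, so we may replace each $V_{B_i}^{(n_i)}$ by $\bar V_{B_i}^{(n_i)}$ in $S^{(n)}_{B'}$. By the induction hypothesis, Lemma 4.3 and (4.3), the norm of $\bar V_{B_i}^{(n_i)}(\zeta_j)$ in $L^r(\mathbb P\otimes P)$ is at most $C_ra_j^{n_i}$. Hölder's inequality gives $\|S_{B'}^{(n)}(0)\|_2\le Ca_j^n$.

For $j>k$, let $G$ be the sum of the $S_{B'}^{(n)}$ over the $4^{j-k}$ blocks $B'\in\mathcal B_j$ contained in $B$. Under $\mathbb P$, each summand is independent of all but boundedly many others. Hence
$$
\sum_{q\ne0}\|G_q\|_2^2\le\operatorname{Var}G(0)\le C(\ell_k/\ell_j)^2a_j^{2n}.
$$
The expectation in (3.5) multiplies $G_q$ by the Gaussian factor of Lemma 4.2. Therefore
$$
[V_B^{(n)}]_k\le C\sum_{j>k}\Big(\frac{\ell_j}{\ell_k}\Big)^{1-\tau}\frac{\ell_k}{\ell_j}\,a_j^n=Ca_k^n\sum_{j>k}\Big(\frac{\ell_j}{\ell_k}\Big)^{(n-1)\tau}\le Ca_k^n.\tag{4.5}
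$$

For item 2, multilinearity and the induction hypothesis give, in the same way,
$$
\|S^{(n)}_{B'}(0)-\tilde S^{(n)}_{B'}(0)\|_2\le Ca_j^n(\ell_T/\ell_j)^{\tau/2}\qquad(j\le T).
$$
For $j>T$ we set $S_{B'}^{(n)}=0$, and this bound follows from item 1. Repeating (4.5) for the difference replaces the exponent $(n-1)\tau$ by $(n-3/2)\tau$, which is still positive. ∎

## 5. The remainder of the expansion

### 5.1. A change of measure

Fix $0\le s\le T\le K$ with $a_s\le a_*$, where $a_*$ is a sufficiently small constant. For $k\ge s$ put
$$
L_k=\log(1/a_k),\qquad\delta_k=a_k^{3/4},\qquad\varepsilon_k=4^sa_s^3\,2^{s-k}.
$$
Since $4^ka_k^{3/\tau}\le\varepsilon_k$, both $4^k\delta_k^{n_0}$ and $4^ke^{-cL_k^2}$ are $O(\varepsilon_k)$.

For $B\in\mathcal B_k$, let $A_B=\max_{n\le n_0}((V_B^{(n)})^*)^{1/n}$. Call $B$ *bad* if $A_B>a_k^{7/8}$. Set
$$
b_k=\sum_{B\in\mathcal B_k\text{ bad}}(1+A_B)^{n_0},\qquad\rho_k=\varepsilon_k+b_k+b_{k+1},\qquad\rho=\sum_{k=s}^T\rho_k,
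$$
with $b_{T+1}=0$. By Markov's inequality,
$$
\|A_B\|_r\le C_ra_k^{15/16}\ \text{ for all }r,k,B\quad\Longrightarrow\quad\|\rho_k\|_r\le C'_r\varepsilon_k\ \text{ for all }r,k.\tag{5.1}
$$
Under Assumption 2.1, the hypothesis of (5.1) holds by Proposition 4.1 and Lemma 4.3.

We truncate the cumulants as follows:
$$
Y_B^{(n)}(\varphi)=\mathbf 1_{\{B\text{ not bad}\}}\mathbf 1_{\{|\varphi|_B\le L_k\}}\bar V_B^{(n)}(\varphi),\qquad Y_B=\sum_{n\le n_0}Y_B^{(n)},\qquad Y_k=\sum_{B\in\mathcal B_k}Y_B.
$$
For $a_*$ small, Lemma 4.3 gives $|Y_B^{(n)}|\le\delta_k^n$ and $|Y_B|\le2\delta_k\le1$. Define a probability $Q$, equal to $P$ on $\mathcal F_s$, by
$$
\frac{dQ}{dP}=\prod_{k=s+1}^T\frac{e^{Y_k(X_k)}}{E[e^{Y_k(X_k)}\mid\mathcal F_{k-1}]}.
$$
The errors made at each scale are $e_T=V_T-V_T(0)-Y_T$ and, for $s<k\le T$,
$$
e_{k-1}(\varphi)=\log Ee^{Y_k(\varphi+\zeta_k)}-Y_{k-1}(\varphi)-U_{k-1}(0)+U_k(0).
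$$
Telescoping gives the exact identity
$$
e^{V_T(X_T)}\,dP=e^{U_s(0)+H}\,dQ,\qquad H=Y_s(X_s)+\sum_{k=s}^Te_k(X_k).\tag{5.2}
$$
Finally, large fields are measured by
$$
\Psi_k(\varphi)=\sum_{B\in\mathcal B_k}|\varphi|_B^2\mathbf 1_{\{|\varphi|_B>L_k\}},\qquad\Theta=\sum_{k=s}^T\delta_k^{1/2}\Psi_k(X_k).
$$

**Proposition 5.1.** *Let $\omega\in\mathbb C^\Lambda$ be arbitrary, and assume that $T=K$ or $b_T=0$.*

1. *For $s\le k\le T$, we have $|e_k|\le C\rho_k+C\delta_k\Psi_k$.*
2. *There is an $\mathcal F_s$-measurable $\Theta_0\ge0$, not depending on $\omega$, such that $E^Q[e^\Theta\mid\mathcal F_s]\le e^{\Theta_0}$ and $\log Ee^{\Theta_0}\le1+C\varepsilon_s$.*

For $a_*$ small, item 1 gives $\sum_k|e_k(X_k)|\le C\rho+\Theta/2$. Taking $T=K$ in (5.2), and using Jensen's inequality for the lower bound, we obtain
$$
E\,Y_s(X_s)-C\rho-1\ \le\ \log Z-U_s(0)\ \le\ \log Ee^{Y_s(X_s)+\Theta_0}+C\rho .\tag{5.3}
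$$

### 5.2. Proof of item 1

Consider first $e_T$. By the case $n=1$ of Lemma 4.3, the blocks that are not bad contribute at most $4\delta_T\Psi_T$. Bad blocks can occur only if $T=K$. In that case we reduce each $\varphi_x$ modulo $2\pi/\beta$, which leaves $V_B^{(1)}$ unchanged and makes $|\varphi|_B\le C$. So $|\bar V_B^{(1)}|\le CA_B$, and bad blocks contribute at most $Cb_T$.

Now let $s<k\le T$. By (3.2), the variables $Y_B(\varphi+\zeta_k)$ have a dependency graph of bounded degree. Apply (3.7) with $n=n_0$, expand the cumulants by multilinearity, and discard the terms of total order larger than $n_0$. Only connected tuples of blocks contribute, so
$$
\log Ee^{Y_k(\varphi+\zeta_k)}=\sum_{B'\in\mathcal B_{k-1}}\sum_{n\le n_0}\mathcal T_{B'}^{(n)}[Y](\varphi)+O(\varepsilon_k).
$$
Without the truncations, (3.4) gives
$$
\mathcal T_{B'}^{(n)}[\bar V](\varphi)=\bar V_{B'}^{(n)}(\varphi)+c_{B'}^{(n)},\qquad c_{B'}^{(n)}=V_{B'}^{(n)}(0)-\sum_{B\in\mathcal B_k,\,B\subset B'}V_B^{(n)}(0).\tag{5.4}
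$$
The constants $c_{B'}^{(n)}$ add up to $U_{k-1}(0)-U_k(0)$. It thus remains to bound the sum over $B'$ and $n$ of
$$
\big|\mathcal T_{B'}^{(n)}[Y](\varphi)-Y_{B'}^{(n)}(\varphi)-c_{B'}^{(n)}\big|.\tag{5.5}
$$

All blocks contributing to $\mathcal T_{B'}^{(n)}[Y]$ or $\mathcal T_{B'}^{(n)}[\bar V]$ belong to the set $\mathcal N(B')$ of blocks of $\mathcal B_k$ within distance $C\ell_k$ of $B'$. Call $B'$ *regular* if, for every $B\in\mathcal N(B')$ with parent $B^\uparrow\in\mathcal B_{k-1}$, neither $B$ nor $B^\uparrow$ is bad and $|\varphi|_{B^\uparrow}\le L_{k-1}$.

If $B'$ is regular, then $Y_{B'}^{(n)}(\varphi)=\bar V_{B'}^{(n)}(\varphi)$. Moreover, by (4.2), the truncations in $\mathcal T_{B'}^{(n)}[Y]$ have no effect unless $|\zeta_k|_B>L_k/2$ for some $B\in\mathcal N(B')$. By (5.4), Lemma 4.3, (4.3) and Hölder's inequality, (5.5) is at most $Ce^{-cL_k^2}$. Regular blocks therefore contribute $O(\varepsilon_k)$.

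There are at most $C(\Psi_{k-1}(\varphi)+b_{k-1}+b_k)$ other blocks. For each of them, the first two terms in (5.5) are $O(\delta_{k-1})$. For the third, Lemma 4.3 and (4.3) give
$$
|c_{B'}^{(n)}|=|\mathcal T_{B'}^{(n)}[\bar V](0)|\le C\max_{B\in\mathcal N(B')}A_B^n\le C\delta_{k}+C\sum_{B\in\mathcal N(B')\text{ bad}}(1+A_B)^{n_0}.
$$
Summing over $B'$ proves item 1. ∎

### 5.3. Proof of item 2

Put $\tilde\zeta_s=X_s$ and $\tilde\zeta_j=\zeta_j$ for $j>s$. If $B\in\mathcal B_k$ has ancestors $B_j\in\mathcal B_j$, then (4.2) gives
$$
|X_k|_B\le\sum_{j=s}^k2^{j-k}|\tilde\zeta_j|_{B_j}\le\max_{s\le j\le k}u_{k-j}|\tilde\zeta_j|_{B_j},\qquad u_i=2(i+1)^22^{-i}\le5 .
$$
Each $B_j$ has $4^{k-j}$ descendants in $\mathcal B_k$, and $\sum_{k\ge j}\delta_k^{1/2}4^{k-j}u_{k-j}^2\le\theta:=C\delta_s^{1/2}$. Since $L_k$ increases with $k$,
$$
\Theta\le\sum_{j=s}^T\Xi_j,\qquad\Xi_j=\theta\sum_{B\in\mathcal B_j}|\tilde\zeta_j|_B^2\mathbf 1_{\{|\tilde\zeta_j|_B>L_j/5\}}.
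$$
Note that $\theta$ is small when $a_*$ is.

*The scales $j>s$.* Write $e^{\Xi_j}=\prod_B(1+f_B)$, where $f_B\ge0$ is a function of $|\zeta_j|_B$. Under $Q$ and given $\mathcal F_{j-1}$, the law of $\zeta_j$ is Gaussian tilted by $\exp\sum_BY_B(X_{j-1}+\zeta_j)$. For $\mathcal A\subset\mathcal B_j$, removing at most $C|\mathcal A|$ terms makes this tilt independent of $(f_B)_{B\in\mathcal A}$. Each term is bounded by $1$, so
$$
E^Q\Big[\prod_{B\in\mathcal A}f_B\,\Big|\,\mathcal F_{j-1}\Big]\le C^{|\mathcal A|}E\prod_{B\in\mathcal A}f_B .
$$
Sum over $\mathcal A$, and split $\mathcal B_j$ into a bounded number $d$ of classes within which the $f_B$ are independent. Hölder's inequality and (4.3) give
$$
E^Q[e^{\Xi_j}\mid\mathcal F_{j-1}]\le E\prod_B(1+Cf_B)\le\prod_B\big(E(1+Cf_B)^d\big)^{1/d}\le\exp(C4^je^{-cL_j^2})\le e^{C\varepsilon_j}.
$$
We may thus take $\Theta_0=\Xi_s+C\varepsilon_s$.

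*The scale $s$.* We have $\Xi_s\le4\theta G^2$, where $G\ge0$ is defined by $G^2=\sum_{B\in\mathcal B_s}(|X_s|_B-L_s/10)_+^2$. By (4.2) and (4.3), $|X_s|_B$ has uniform Gaussian tails, so $EG^2\le C\varepsilon_s$.

The Sobolev embedding on each block gives, for smooth $f$,
$$
\sum_{B\in\mathcal B_s}|f|_B^2\le C\sum_{i=1}^5\ell_s^{2i-2}\|\partial^if\|^2_{L^2(\mathbb T)}.
$$
By (3.1), $|p|^2(1+\ell_s|p|)^8\sum_{i\le s}\gamma_i(p)\le C$. Hence $G$ is a $C$-Lipschitz function of the Gaussian vector $(\alpha,\alpha')$. For $\theta$ small, Gaussian concentration yields
$$
Ee^{\Xi_s}\le e^{8\theta EG^2}\,Ee^{8\theta(G-EG)^2}\le2e^{C\varepsilon_s}.\qquad∎
$$

## 6. Convergence of the Gibbs measures: Proof of Theorem 2.2

If $\beta^2<4\pi$, take $\tau=1-\eta$. If $\beta^2\ge4\pi$, take the $\tau$ of the statement, decreased if necessary so that $\tau<1$; in that case $\lambda_N\to0$. In both cases we can choose $\bar\lambda$, and then $s$, independently of $N$. In this section constants may depend on them.

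### 6.1. The small scales

Fix $p\ne0$. Let $G$ be a linear combination of $(\alpha_{k,p},\alpha'_{k,p})_{k\le K}$ with variance one, and put $h(x)=E[GX_K(x)]$. This function has frequency $p$ and amplitude at most $C/|p|$, so it is uniformly bounded and Lipschitz. By the Cameron–Martin formula,
$$
\log\langle e^{uG}\rangle=u^2/2+\log Z(\omega e^{i\beta uh})-\log Z(\omega).
$$
By (5.1), (5.3) and $|Y_s|\le4^s$, the variable $\log Z-U_s(0)$ is bounded in every $L^r(\mathbb P)$. Replacing $\omega$ by $\omega e^{i\beta uh}$ preserves its law and turns $U_s(0)$ into $U_s(uh)$. Orthogonality, (4.1), Proposition 4.1 and (3.6) bound $U_s(uh)-U_s(0)$ in every $L^r$. Thus, uniformly in $N$, $p$ and $G$,
$$
\big\|\log\langle e^{uG}\rangle\big\|_r\le C_{u,r}.\tag{6.1}
$$

Since $\langle G^2\rangle\le(1+\log\langle e^{|G|}\rangle)^2$, we get $\mathbb E\langle G^2\rangle\le C$. Applying this to the Fourier coefficients of $X_K-X_m$ gives
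$$
\mathbb E\big\langle\|\Pi_N(X_K-X_m)\|^2_{H^{-\nu}}\big\rangle\le C\sum_{p\in2\pi\mathbb Z^2\setminus\{0\}}|p|^{-2\nu}\min(\ell_m^2,|p|^{-2})\xrightarrow[m\to\infty]{}0.\tag{6.2}
$$

### 6.2. Removing the cutoff

Let $s\le m<T$, and assume $T=K$ or $b_T=0$. Put $H_m=Y_s(X_s)+\sum_{k=s}^{m-1}e_k(X_k)$. By telescoping, the restriction of $e^{H_m}Q$ to $\mathcal F_m$ is proportional to $e^{Y_m(X_m)}P$. Call the corresponding probability $\pi^T_m$. Proposition 5.1 gives
$$
|H|,|H_m|\le4^s+C\rho+\Theta/2,\qquad|H-H_m|\le C\sum_{k\ge m}\rho_k+C\delta_m^{1/2}\Theta,
$$
and $E^Qe^\Theta\le C$. By (5.2), the total variation distance on $\mathcal F_m$ satisfies
$$
\|P^T-\pi_m^T\|_{\mathcal F_m}\le\frac{2E^Q|e^H-e^{H_m}|}{E^Qe^H}\le Ce^{C\rho}\Big(\sum_{k\ge m}\rho_k+\delta_m^{1/2}\Big).
$$
By (5.1), the right side tends to zero in probability as $m\to\infty$, uniformly in $T$ and $N$. Also $\mathbb P(b_T\ne0)\le C\varepsilon_T$.

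We now compare the cutoffs $T$ and $K$. With probability at least $1-C\varepsilon_m$, no block of $\mathcal B_m$ is bad for either cutoff. On this event, Lemma 4.3 and item 2 of Proposition 4.1 bound the uniform distance between the two versions of $Y_m$ by a variable of mean at most $C_m\ell_T^{\tau/2}$. This controls $\|\pi_m^T-\pi_m^K\|_{\mathcal F_m}$, and therefore
$$
\lim_{m\to\infty}\limsup_{T\to\infty}\limsup_{N\to\infty}\mathbb E\|P^K-P^T\|_{\mathcal F_m}=0.\tag{6.3}
$$

### 6.3. Identification of the limit

Let $\mu_N^{m,T}$ be the law of $\Pi_NX_m$ under $P^T$, and let $\mathrm d$ be the bounded Lipschitz metric on $\mathcal P$, which is complete. By (6.2) and (6.3), for every sequence $T_m$ growing fast enough,
$$
\lim_{m\to\infty}\limsup_{N\to\infty}\mathbb E\,\mathrm d(\mu_N,\mu_N^{m,T_m})=0.\tag{6.4}
$$

Fix $m$ and $T$. We have $V_T(X_T)=Ng_T\operatorname{Re}\xi_N(e^{i\beta X_T})$, and by Lemma 3.1
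$$
Ng_T=\lambda_N\exp\Big(\frac{\beta^2}2\sum_{k\le T}\Gamma_k(0)-\frac{\beta^2}2\sum_{k\le K}\gamma_k(0)\Big)\longrightarrow\lambda c_T,
$$
where $c_T$ depends only on $\beta$ and $T$. The fields $X_m$ and $X_T$ converge in $L^2(P;H^4)$ to smooth fields $X_m^\infty$ and $X_T^\infty$. By interpolation, $\|e^{i\beta f}\|_{H^{3/2}}\le C(1+\|f\|_{H^4})^{3/2}$. Fernique's theorem then makes the densities $e^{V_T(X_T)}$ uniformly integrable when $\xi_N$ stays bounded in $H^{-3/2}$.

Consequently, whenever $\xi_N\to\xi$ in $H^{-3/2}$, the measure $\mu_N^{m,T}$ converges. Its limit $\mu^{m,T}(\xi)$ is the law of $X^\infty_m-\int_{\mathbb T} X_m^\infty$ under the probability proportional to
$$
\exp\big(\lambda c_T\operatorname{Re}\xi(e^{i\beta X_T^\infty})\big)\,P .
$$
By the extended continuous mapping theorem, $(\xi_N,\mu_N^{m,T})$ converges in law to $(\xi,\mu^{m,T}(\xi))$, jointly for finitely many pairs $(m,T)$.

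It now follows from (6.4) that $\mu^{m,T_m}(\xi)$ is Cauchy in probability. Call its limit $\mu^\xi_\lambda$. A second use of (6.4) gives $(\xi_N,\mu_N)\to(\xi,\mu_\lambda^\xi)$ in law.

The measures $\mu^{m,T}(\xi)$ depend only on $\beta$ and $\lambda$, and $(T_m)$ can be chosen common to any two disorder laws and sequences $(g_N)$. The limit is therefore universal. For $\lambda=0$ it is the law of the free field. ∎

## 7. The quenched mean: Proof of Theorems 2.3 and 2.4

In this section $\eta<1$ and the $\omega_x$ are Gaussian. We take $\tau=1-\eta$, $\bar\lambda=gN^\tau$ and $T=K$. Constants depend only on $\beta$. Both theorems follow from the next estimate.

**Proposition 7.1.** *There are $a_{**},c>0$ with the following property. Suppose that $s\ge0$ and $a=a_s=g(N\ell_s)^\tau$ satisfy*
$$
a\le a_{**},\qquad2^sa\ge1,\qquad N\ell_sa\ge1 .
$$
*Then for every real function $h$ on $\Lambda$,*
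$$
\mathbb E\big[\langle\mathcal E(\varphi,h)\rangle^2\big]\ge ca^5\sum_{|p|\le2^s}|p|^2|\hat h(p)|^2 .
$$

We have no detailed control of the scales above $\ell_s$. We shall perturb the covariance of the disorder at a smaller scale $\ell$, and show that the resulting change in the free energy exceeds the total contribution of those scales.

### 7.1. Proof of Proposition 7.1

Put $M=a^{-1/16}$ and $\ell=\ell_s/M$, so that $N\ell\ge1$. Let $J$ be the uniform probability on $\mathcal A=\{z\in\Lambda:\ell\le|z|\le2\ell\}$. For $|t|\le1$ define
$$
\omega^t=\omega+tJ*\omega,\qquad f(t)=\mathbb E\log Z(\omega^t).
$$
The function $f$ is convex, since $V$ is linear in $\omega$. The covariance of $\omega^t$ is
$$
\mathbb E[\omega^t_x\overline{\omega^t_y}]=\mathbf 1_{x=y}+J_t(x-y),\qquad J_t=2tJ+t^2J*J .
$$
Its operator norm is at most $4$. The kernel $J_t$ is supported in $\{|z|\le4\ell\}$ and bounded by $C(N\ell)^{-2}$. In Steps 1–3, all quantities from Sections 3–5 are evaluated at $\omega^t$.

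**Step 1: transferring the estimates.** Let $G$ be a polynomial of degree at most $n$, with $n\geq2$, in the variables of $B^*$, where $B\in\mathcal B_k$ and $k\ge s$. By Wick's formula,
$$
\mathbb EG(\omega^t)=\mathbb E[(e^{\mathcal D}G)(\omega)],\qquad\mathcal D=\sum_{x,y}J_t(x-y)\partial_{\omega_x}\partial_{\bar\omega_y}.
$$
The Hilbert–Schmidt norm of $J_t$ on $B^*\times B^*$ is at most $CM^24^{s-k}$. By Cauchy–Schwarz and the Hermite expansion, $\|\mathcal DG\|_2\le C_nM^24^{s-k}\|G\|_2$. Each application of $\mathcal D$ lowers the degree by two, so
$$
|\mathbb EG(\omega^t)-\mathbb EG(\omega)|\le C_nM^n4^{s-k}\|G(\omega)\|_2.\tag{7.1}
$$

Apply (7.1) to the even powers of $(V_B^{(n)})^*$. This gives $\|A_B\|_r\le C_rMa_k\le C_ra_k^{15/16}$. Hence $\mathbb E\rho\le C4^sa^3$ by (5.1).

Next apply (7.1) to each summand of (3.5), at $\varphi=0$. A summand of level $j$ has norm at most $Ca_j^n$ for the original disorder, by Proposition 4.1 and orthogonality. Summing over $j>s$ and over the $4^j$ blocks of level $j$ gives
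$$
\big|\mathbb EV_s^{(n)}(0;\omega^t)-\mathbb EV_s^{(n)}(0;\omega)\big|\le C4^s(Ma)^n\le C4^sa^2\qquad(3\le n\le n_0).\tag{7.2}
$$

**Step 2: the second order.** The first order terms have mean zero. Let $\Gamma=\sum_{k>s}\Gamma_k$ and $\mathsf w(z)=e^{-\beta^2\Gamma(0)}(e^{\beta^2\Gamma(z)}-1)$. For $B\in\mathcal B_s$, the law of total covariance gives
$$
\mathbb EV_B^{(2)}(\varphi)=\frac{g^2}4\sum_{x\in B}\sum_{y}\big(\mathbf 1_{x=y}+J_t(x-y)\big)\mathsf w(x-y)\cos\beta(\varphi_x-\varphi_y).\tag{7.3}
$$
By Lemma 3.1, $\Gamma(z)=\frac1{2\pi}\log\frac{\ell_s}{|z|\vee N^{-1}}+O(1)$ for $|z|\le\ell_s$. For $M$ large we thus have $\mathsf w(z)\asymp(1\vee N|z|)^{-2\eta}$ on $\{|z|\le4\ell\}$. Since $\eta<1$,
$$
\sum_zJ(z)\mathsf w(z)\asymp(N\ell)^{-2\eta},\qquad0\le\sum_z(J*J)(z)\mathsf w(z)\le C(N\ell)^{-2\eta}.
$$
Put $\Sigma=g^2N^2(N\ell)^{-2\eta}=4^sa^2M^{2\eta}$. For a sufficiently small constant $t_0>0$, (7.3) yields
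$$
\mathbb EV_s^{(2)}(0;\omega)-\mathbb EV_s^{(2)}(0;\omega^{-t_0})\ge c\,\Sigma.\tag{7.4}
$$

**Step 3: the large scales.** Fix a deterministic $\varphi$ and a block $B\in\mathcal B_s$ with $|\varphi|_B\le L_s$. In (7.3) we have $|\varphi_x-\varphi_y|\le8L_s/M$, so
$$
|\mathbb E\bar V_B^{(2)}(\varphi)|\le Ca^2M^{2\eta-2}L_s^2\le Ca^2 .
$$
The covariance of $\omega^t$ has bounded operator norm, so $\mathbb E[\bar V_B^{(1)}(\varphi)^2]\le Ca^2$. The terms $Y_B^{(n)}$ with $n\ge3$ are $O(a^{9/4})$. By Step 1, removing the indicator that $B$ is not bad changes the means of the terms $n=1,2$ by $O(a^2)$. Altogether,
$$
|\mathbb EY_B(\varphi)|+\mathbb E[Y_B(\varphi)^2]\le Ca^2.
$$
This also holds when $|\varphi|_B>L_s$, because then $Y_B(\varphi)=0$.

As functions of the disorder, the $Y_B(\varphi)$ have a dependency graph of bounded degree. So (3.7) with $n=2$ gives, uniformly in $\varphi$,
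$$
|\mathbb EY_s(\varphi)|\le C4^sa^2,\qquad\log\mathbb Ee^{Y_s(\varphi)}\le C4^sa^2.
$$
Now take the disorder expectation of (5.3). On the right, move $\mathbb E$ inside the logarithm by Jensen's inequality, recalling that $\Theta_0$ does not depend on the disorder. Since $4^sa^2\ge1$, we obtain
$$
|f(t)-\mathbb EU_s(0;\omega^t)|\le C4^sa^2.\tag{7.5}
$$

**Step 4: the second chaos.** By (7.2), (7.4) and (7.5), $f(0)-f(-t_0)\ge c\Sigma-C4^sa^2$. If $a_{**}$ is small, then $M^{2\eta}$ is large and the first term dominates. Convexity gives $f'(0)\ge c\Sigma$.

For $x\ne y$, put $\mathsf c(x-y)=\mathbb E[\bar\omega_x\omega_y\log Z(\omega)]$. Gaussian integration by parts gives $f'(0)=2N^2\sum_zJ(z)\operatorname{Re}\mathsf c(z)$. By Cauchy–Schwarz,
$$
\sum_{z\in\mathcal A}|\mathsf c(z)|^2\ge cg^4(N\ell)^{2-4\eta}.\tag{7.6}
$$

By (2.1), $\langle\mathcal E(\varphi,h)\rangle$ is the derivative of $\log Z(\omega e^{i\beta uh})$ at $u=0$. Rotation invariance then gives
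$$
\mathbb E\big[\bar\omega_x\omega_y\langle\mathcal E(\varphi,h)\rangle\big]=i\beta(h_x-h_y)\,\mathsf c(x-y).
$$
The variables $(\omega_x\bar\omega_y)_{x\ne y}$ are orthonormal. Bessel's inequality and Parseval's identity yield
$$
\mathbb E\big[\langle\mathcal E(\varphi,h)\rangle^2\big]\ge\beta^2N^2\sum_p|\hat h(p)|^2\sum_{z\in\mathcal A}|\mathsf c(z)|^2|e^{ip\cdot z}-1|^2 .
$$
For $|p|\le2^s$ and $z\in\mathcal A$ we have $|p\cdot z|\le4/M\le1$. Since $\mathsf c$ is invariant under quarter turns, the inner sum is at least $c|p|^2\ell^2\sum_{\mathcal A}|\mathsf c|^2$. We conclude by (7.6), because $g^4(N\ell)^{4\tau}=a^4M^{-4\tau}\ge a^5$. ∎

### 7.2. Proof of Theorem 2.3

By Theorem 2.2 we may use Gaussian disorder. Let $h(x)=\cos(2\pi x_1)$. Then $\mathcal E(\varphi,h)=(4\pi^2+o(1))\Phi(h)$, with a deterministic $o(1)$, and $\mathcal E(h,h)\to2\pi^2$. By (6.1), $\langle e^{u\Phi(h)}\rangle$ is tight for each $u$, and $\langle\Phi(h)\rangle$ is bounded in every $L^r(\mathbb P)$. These quantities therefore converge in law, jointly with $\xi_N$, to their analogues under $\mu_\lambda^\xi$.

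Since $\lambda>0$ and $\tau<1$, Proposition 7.1 applies with a fixed large $s$ for all large $N$, and $a$ stays bounded away from zero. Hence the mean of $\Phi(h)$ under $\mu^\xi_\lambda$ has a positive second moment. It is centered by (2.1), so it is not constant.

Now set
$$
\psi_\xi(u)=\log\int e^{4\pi^2u\Phi(h)}\,d\mu^\xi_\lambda-\pi^2u^2,\qquad\mathcal R\xi=e^{i\beta h}\xi .
$$
Passing to the limit in (2.1), for the two disorders $\omega$ and $\omega e^{i\beta h}$, gives almost surely
$$
\psi_{\mathcal R\xi}(u)=\psi_\xi(1+u)-\psi_\xi(1)\qquad\text{for all }u.\tag{7.7}
$$
The map $\mathcal R$ preserves the law of white noise. It is mixing, because multiplication by $e^{in\beta h}$ tends weakly to zero on $L^2(\mathbb T)$ as $n\to\infty$.

By (7.7), the event that $\psi_\xi$ is a polynomial of degree at most two is invariant, so it has probability zero or one. Suppose it has probability one, and write $\psi_\xi(u)=A_1u+A_2u^2$. Then (7.7) gives $A_1\circ\mathcal R^n=A_1+2nA_2$. The law of the left side does not depend on $n$, so $A_2=0$. Thus $A_1$ is invariant, hence constant. But $A_1$ is $4\pi^2$ times the mean of $\Phi(h)$, which is not constant. ∎

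### 7.3. Proof of Theorem 2.4

Let $h$ be such that $\mathcal E(\varphi,h)=\varphi_x-\varphi_0$ for all $\varphi$. The usual asymptotics of the lattice Green function give $\mathcal E(h,h)=\frac1\pi\log n+O(1)$. If $Ng^{1/\tau}$ is at most a given constant, the theorem follows from (2.2) by enlarging $C$.

Otherwise, choose $s\ge0$ with $a_{**}/2<a_s\le a_{**}$. Then $N\ell_s\asymp g^{-1/\tau}$ and $2^s\asymp Ng^{1/\tau}$. The hypotheses of Proposition 7.1 therefore hold when $g\le g_0$ and $Ng^{1/\tau}$ is large enough. Since $|\hat h(p)|\ge c|e^{ip\cdot x}-1|/|p|^2$,
$$
\mathbb E\big[\langle\varphi_x-\varphi_0\rangle^2\big]\ge c\sum_{0<|p|\le2^s}\frac{|e^{ip\cdot x}-1|^2}{|p|^2}\ge c\log(2^s|x|)-C\ge c\log(g^{1/\tau}n)-C .
$$
Together with (2.2), this proves the theorem. ∎
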